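\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Isoperimetric surfaces in all lens spaces]{A short solution of the isoperimetric problem in all lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every isoperimetric surface in a lens space $L(p,q)$ is a geodesic sphere or a torus of revolution about a closed geodesic. Viana proved this for sufficiently large $p$ by compactness arguments. Our proof compares the squared isoperimetric profile with two explicit functions, and it works for all $p\geq 2$.
\end{abstract}
\maketitle

\section{Introduction}

Among the regions of a given volume in a Riemannian manifold, which have the least boundary area? In a closed three-manifold such regions exist, and they are bounded by smooth stable surfaces of constant mean curvature \cite{M}. Identifying these surfaces is much harder. Symmetrization does it in the simply connected space forms, and reduces it to the study of an ODE in products such as $\mathbb{S}^2\times\mathbb{S}^1$ \cite{PR}. In quotients with less symmetry the main obstacle is to exclude surfaces of genus at least two. For flat quotients we refer to \cite{HPRR,Mi} and to the recent preprints \cite{DLL,O} on the cube and the cubic torus.

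This paper concerns quotients of the round sphere. Ritor\'e and Ros \cite{RR} solved the problem in $\mathbb{RP}^3=L(2,1)$. Viana \cite{V} solved it in the lens spaces $L(p,q)$ with $p\geq p_0$, where $p_0$ comes from an argument by contradiction and is not explicit. He also settled the case $p=3$, using the solution of the Willmore conjecture \cite{MN}. We give a short proof of his main theorem, with $p_0=2$.

\begin{theorem}\label{main}
Let $p\geq 2$ and let $q$ be prime to $p$. Every isoperimetric surface in $L(p,q)$ is a geodesic sphere or a torus of revolution about a closed geodesic. Moreover, if $m=2\pi^2/p$ is the volume of $L(p,q)$, then the least area enclosing a volume $v\leq m/2$ is
\[
\min\big\{S(v),\,2\sqrt{v(m-v)}\big\},
\]
where $S(v)$ is the boundary area of a geodesic ball of volume $v$ in $\mathbb{S}^3$.
\end{theorem}

Here a torus of revolution is a torus formed by the points at a fixed distance from a closed geodesic. We know of no earlier solution for $4\leq p<p_0$. The other results of \cite{V}, on stable surfaces in $L(3,q)$ and on Berger spheres, are not considered here.

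The proof goes as follows. Let $I(v)$ be the least area enclosing volume $v$. The function $I^2-S^2$ is concave, so spheres minimize up to some volume $v_0$ and not between $v_0$ and $m/2$. On $[v_0,m/2]$ the function $I^2-4v(m-v)$ is concave and nondecreasing, which bounds the mean curvature of minimizers from below. In genus at least two, stability bounds it from above. It turns out that
\[
\frac{v^2\,(4\pi-I(v))}{I(v)^3}
\]
is then at least $1/8$, whereas at $v_0$ it is at most $1/9$. Hence the spheres can only be followed by tori, and by monotonicity the tori persist up to half the volume.

Like \cite{V}, we start from Hopf's theorem and from two facts about stable surfaces due to Ritor\'e and Ros; their short proofs are included in the Appendix. From there, \cite{V} uses Cheeger--Gromov limits of rescaled lens spaces, curvature estimates, a multiplicity one compactness theorem, a dichotomy for the orbits of $\mathbb{Z}_p$, and theorems of Allard, da Silveira and Korevaar--Kusner--Solomon. None of these is needed here.

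The method has clear precedents. The differential inequality for $I$ is due to Bavard and Pansu \cite{BP}; see \cite{MJ} for comparisons with the profile of spheres. Viana already uses it to show that tori minimize between two volumes at which they are known to do so. The idea of playing it against the Ritor\'e--Ros bound, at the volume where spheres stop minimizing, belongs to Hauswirth, P\'erez, Romon and Ros \cite{HPRR}, who applied it to flat $T^2\times\mathbb{R}$; it is also used in \cite{DLL}. What we add is a form of this argument in curvature one, and the observation that in a lens space it decides all volumes. The reason is that a single family of tori runs symmetrically through half the volume, so nothing has to be known there in advance.

\section{Preliminaries}

Throughout, $M$ is a closed connected orientable three-manifold of constant curvature $1$ and volume $m$. We write $|\cdot|$ for both volume and area.

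\subsection{Isoperimetric regions}
A set $\Omega\subset M$ of finite perimeter and volume $v\in(0,m)$ is an \emph{isoperimetric region} if no set of volume $v$ has smaller perimeter. Its complement is then isoperimetric as well. We use the standard existence and regularity theorem, see \cite{M}.

\begin{theorem}
Isoperimetric regions exist for every $v\in(0,m)$. Up to a null set, each of them is an open set bounded by a smooth closed embedded surface of constant mean curvature.
\end{theorem}

We call $\Sigma=\partial\Omega$ an \emph{isoperimetric surface} enclosing volume $v$. Its principal curvatures $k_1,k_2$ are the eigenvalues of $A=\nabla N$, where $N$ is the outer unit normal, and its mean curvature is $H=(k_1+k_2)/2$. Its Gauss curvature is $K=1+k_1k_2$.

\subsection{Stability}
By the second variation formula \cite{BCE}, an isoperimetric surface is \emph{stable}: every Lipschitz function $f$ with $\int_\Sigma f=0$ satisfies
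\begin{equation}\label{stability}
Q(f):=\int_\Sigma |\nabla f|^2-(2+|A|^2)f^2\;\geq\;0 .
\end{equation}
Locally constant test functions show that $\Sigma$ is connected. Being a boundary, it is orientable. We denote its genus by $g$.

\begin{theorem}[Hopf; Ritor\'e--Ros \cite{RR}]\label{stable}
Let $\Sigma\subset M$ be a closed connected orientable stable surface of constant mean curvature $H$.
\begin{enumerate}
\item If $g=0$, then $\Sigma$ is totally umbilical.
\item If $g=1$, then $\Sigma$ is flat.
\item If $g\geq 2$, then $(1+H^2)|\Sigma|\leq 2\pi$.
\end{enumerate}
\end{theorem}

\subsection{Isoperimetric profile}
Let $I(v)$ be the area of an isoperimetric surface enclosing volume $v$, and put $I(0)=I(m)=0$. Then $I(v)=I(m-v)$, and it is well known that $I$ is continuous on $[0,m]$, see \cite{BP} or \cite[Proposition 2.3]{Mi}.

An \emph{upper barrier} for a function $f$ at $v$ is a smooth function $\psi$, defined near $v$, with $\psi\geq f$ and $\psi(v)=f(v)$. If $f$ is constant near $v$, then $\psi$ has a local minimum at $v$, so $\psi''(v)\geq0$. The next two lemmas are standard, compare \cite{BP,HPRR}.

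\begin{lemma}\label{barrier}
Let $\Sigma$ be an isoperimetric surface enclosing volume $v$, with area $a$, mean curvature $H$ and genus $g$. Then $I^2$ has an upper barrier $\psi$ at $v$ with
\[
\psi'(v)=4Ha,\qquad \psi''(v)=-8+\frac{16\pi(1-g)}{a}.
\]
\end{lemma}

\begin{proof}
By the Gauss--Bonnet theorem, the parallel surface at a small signed distance $t$ from $\Sigma$ has area
\begin{align*}
a(t)&=\int_\Sigma(\cos t+k_1\sin t)(\cos t+k_2\sin t)\\
&=a\cos 2t+Ha\sin 2t+4\pi(1-g)\sin^2t .
\end{align*}
It encloses a volume $v(t)$ with $v'(t)=a(t)>0$. So $\psi(v(t))=a(t)^2$ defines an upper barrier for $I^2$. Differentiating gives $\psi'(v(t))=2a'(t)$ and $\psi''(v(t))=2a''(t)/a(t)$. Now put $t=0$.
\end{proof}

\begin{lemma}\label{concave}
Let $f$ be continuous on a closed interval. If at each interior point $v$ it has an upper barrier with $\psi''(v)\leq 0$, then $f$ is concave.
\end{lemma}

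\begin{proof}
Otherwise $f$ goes below its chord $\ell$ over some subinterval $[\alpha,\beta]$. For small $\varepsilon>0$, the function $f(x)-\ell(x)+\varepsilon(x-\alpha)(\beta-x)$ then attains its minimum on $[\alpha,\beta]$ at an interior point $v$. Every upper barrier for $f$ at $v$ has $\psi''(v)\geq 2\varepsilon$, a contradiction.
\end{proof}

\section{The isoperimetric problem in the lens spaces}

Let $\mathbb{S}^3$ be the unit sphere of $\mathbb{C}^2$. The lens space $M=L(p,q)$ is its quotient by the free action of $\mathbb{Z}_p$ generated by
\[
(z_1,z_2)\longmapsto (e^{2\pi i q/p}z_1,\;e^{2\pi i/p}z_2).
\]
Thus $m=2\pi^2/p$. Let $\Pi:\mathbb{S}^3\to M$ be the covering map.

\subsection{Spheres and tori}
For $0<r<\pi/2$, the Clifford torus $C_r=\{|z_2|=\sin r\}$ bounds the tube of radius $r$ about the great circle $\{z_2=0\}$. This tube is $\mathbb{Z}_p$-invariant. Its quotient has volume $m\sin^2r$ and boundary area $m\sin 2r$. Therefore
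\begin{equation}\label{tori}
I(v)\leq T(v):=2\sqrt{v(m-v)}\qquad\text{for } 0\leq v\leq m .
\end{equation}

The profile of spheres is the increasing function $S$ on $[0,\pi^2]$ given by
\[
S(v)=4\pi\sin^2 s,\qquad v=\int_0^s4\pi\sin^2t\,dt,\qquad 0\leq s\leq \pi/2 .
\]
Small balls embed in $M$, so $I(v)\leq S(v)$ for small $v$. Direct differentiation gives
\begin{equation}\label{models}
(S^2)''=-8+\frac{16\pi}{S},\qquad (T^2)'=4(m-2v),\qquad (T^2)''=-8 .
\end{equation}

\begin{lemma}\label{low}
Let $\Sigma$ be an isoperimetric surface enclosing volume $v\leq m/2$.
\begin{enumerate}
\item If $g=0$, then $\Sigma$ is a geodesic sphere and $I(v)\geq S(v)$.
\item If $g=1$, then $\Sigma$ is a torus of revolution about a closed geodesic and $I(v)=T(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The components $\Sigma_1,\dots,\Sigma_n$ of $\Pi^{-1}(\Sigma)$ are congruent closed embedded surfaces. We apply Theorem \ref{stable}. If $g=0$, they are round spheres. If $g=1$, then $k_1k_2=-1$, so they have two distinct constant principal curvatures; it is classical that such surfaces are congruent to a Clifford torus \cite[Theorem 3.29]{CR}. Thus the $\Sigma_i$ bound congruent open sets $U_i$ of volume at most $\pi^2$, which are balls, or tubes of radius $r\leq\pi/4$ about great circles.

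The $U_i$ are pairwise disjoint. Indeed, for $i\neq j$, the side of $\Sigma_i$ not containing $\Sigma_j$ and the side of $\Sigma_j$ not containing $\Sigma_i$ have disjoint closures. Their volumes add up to less than $2\pi^2$, and each is $|U_1|$ or $2\pi^2-|U_1|$. So these sides are $U_i$ and $U_j$.

The indicator function of $U=\bigcup U_i$ therefore jumps exactly across $\Pi^{-1}(\Sigma)$. Hence $U$ is the preimage of one of the two sides of $\Sigma$. Let $w\in\{v,m-v\}$ be the volume of that side.

If $g=0$, then $n=p$ because $\Sigma$ is simply connected. So $\Pi$ maps the ball $U_1$ isometrically onto that side, and $I(v)=S(w)\geq S(v)$.

If $g=1$, then $w=nm\sin^2r$ and $I(v)=nm\sin 2r$, so
\[
I(v)^2=4w(nm-w)\geq 4w(m-w)=T(v)^2 .
\]
By \eqref{tori}, equality holds and $n=1$. The tube $U=U_1$ is $\mathbb{Z}_p$-invariant, hence so is its core circle. This circle projects to a closed geodesic, and $\Sigma$ is the set of points at distance $r$ from it.
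\end{proof}

\subsection{Excluding higher genus}
Consider the continuous function
\[
R(v)=\frac{v^2\,(4\pi-I(v))}{I(v)^3},\qquad 0<v\leq m/2 .
\]

\begin{lemma}\label{gap}
Let $0<v\leq m/2$ and $a=I(v)$.
\begin{enumerate}
\item If $a=S(v)$, then $R(v)\leq 1/9$.
\item If some isoperimetric surface enclosing volume $v$ has $g\geq2$ and $Ha\geq m-2v$, then $R(v)\geq 1/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $a=4\pi\sin^2s$ with $0<s<\pi/2$. Then $4\pi-a=a\cot^2s$, and
\[
v\cos s\leq\int_0^s4\pi\sin^2t\,\cos t\,dt=\frac{a\sin s}{3}.
\]
Hence $R(v)=(v\cot s)^2/a^2\leq 1/9$.

(2) By \eqref{tori} and the hypothesis on $H$,
\[
a^2\leq 4v(m-v)\leq 4v^2+4vHa\leq 4v^2+8v^2H^2+\frac{a^2}{2}.
\]
Together with Theorem \ref{stable}(3), this gives
\[
a^2\leq 8v^2(1+2H^2)\leq 8v^2\Big(\frac{4\pi}{a}-1\Big)=8a^2R(v).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{low}, and by passing to complements, the classification follows once we show that $g\leq 1$ for every isoperimetric surface enclosing a volume $v\leq m/2$. Below, $\psi$ is the barrier that Lemma \ref{barrier} attaches to an arbitrary isoperimetric surface enclosing volume $v$, and $a=I(v)$.

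\medskip
\noindent\emph{Step 1: comparison with spheres.}
Let $E=I^2-S^2$ on $[0,m/2]$. At an interior point $v$ it has the upper barrier $\psi-S^2$, and by \eqref{models}
\begin{equation}\label{Ebarrier}
(\psi-S^2)''(v)=16\pi\Big(\frac{1-g}{I(v)}-\frac{1}{S(v)}\Big).
\end{equation}
This is negative if $g\geq 1$, and it is nonpositive if $g=0$ by Lemma \ref{low}(1). So $E$ is concave by Lemma \ref{concave}. Since $E(0)=0$ and $E\leq0$ near $0$, it is nonincreasing. Hence there is $v_0\in[0,m/2]$ with
\[
E=0\ \text{ on }[0,v_0],\qquad E<0\ \text{ on }(v_0,m/2].
\]
If $0<v<v_0$, then $E$ is constant near $v$, so \eqref{Ebarrier} is nonnegative and $g=0$. If $v_0<v\leq m/2$, then $g\geq1$ by Lemma \ref{low}(1). Taking complements, we get $g\geq 1$ for all $v\in(v_0,m-v_0)$.

\medskip
\noindent\emph{Step 2: comparison with tori.}
Let $D=I^2-T^2$ on $[0,m]$. Then $D\leq0$ and $D(v)=D(m-v)$. The upper barrier $\psi-T^2$ satisfies
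\begin{equation}\label{Dbarrier}
\begin{aligned}
(\psi-T^2)'(v)&=4\big(Ha-(m-2v)\big),\\
(\psi-T^2)''(v)&=16\pi(1-g)/a .
\end{aligned}
\end{equation}
By Step 1 and Lemma \ref{concave}, $D$ is concave on $[v_0,m-v_0]$. Being symmetric, it is nondecreasing on $[v_0,m/2]$. In particular $v_0>0$, because $D(0)=0$ while $I\leq S<T$ for small $v>0$.

If $v_0\leq v<m/2$, then immediately to the right of $v$ we have $\psi-T^2\geq D\geq D(v)$. So the first derivative in \eqref{Dbarrier} is nonnegative, that is,
\[
Ha\geq m-2v .
\]
This also holds at $v=m/2$, if we choose the side of the surface for which $H\geq0$. By Lemma \ref{gap}(2),
\begin{equation}\label{high}
v\in[v_0,m/2]\ \text{ and }\ g\geq 2\quad\Longrightarrow\quad R(v)\geq 1/8 .
\end{equation}

\medskip
\noindent\emph{Step 3: the transition.}
Since $I(v_0)=S(v_0)$, Lemma \ref{gap}(1) gives $R(v_0)\leq 1/9$. By \eqref{high}, $g\leq1$ at $v=v_0$. It remains to treat $v\in(v_0,m/2]$, so suppose that $v_0<m/2$.

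For all $v>v_0$ close to $v_0$ we have $R(v)<1/8$ by continuity. For these volumes $g=1$, by \eqref{high} and Step 1, and so $D(v)=0$ by Lemma \ref{low}(2). But $D$ is nonpositive, and nondecreasing on $[v_0,m/2]$. Therefore it vanishes on $[v_0,m/2]$, and by symmetry on $[v_0,m-v_0]$. At any $v\in(v_0,m/2]$ the function $D$ is now locally constant. So the second derivative in \eqref{Dbarrier} is nonnegative, which means that $g\leq1$.

This proves the classification. Finally, $E$ and $D$ are nonpositive on $[0,m/2]$, and at each point one of them vanishes. Thus $I=\min\{S,T\}$ there.
\end{proof}

\section{Appendix}

For completeness we prove Theorem \ref{stable}. Nothing here is new: part (1) is Hopf's argument, and parts (2) and (3) are due to Ritor\'e and Ros \cite{RR}, the last by the method of Hersch \cite{H} and Yang--Yau \cite{YY}.

\begin{proof}[Proof of Theorem \ref{stable}]
Put $c=1+H^2$ and $u=|k_1-k_2|/(2\sqrt c)$. Then
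\[
K=c(1-u^2),\qquad 2+|A|^2=2c(1+u^2)=4c-2K .
\]
By the Codazzi equation, the $(2,0)$-part of the second fundamental form is a holomorphic quadratic differential. Its norm is a constant multiple of $u$.

(1) A holomorphic quadratic differential on a sphere is zero, so $u\equiv0$.

(2) On a torus the differential vanishes everywhere or nowhere. The first case would give $K=c>0$, contrary to Gauss--Bonnet. So $u>0$, and the modulus of the differential is a flat metric, equal to a constant multiple of $u\,ds^2$. Hence
\[
\Delta\log u=2K=2c(1-u^2).
\]
Suppose that $u\not\equiv1$. Since $\int_\Sigma K=0$, both $W_+=\{u>1\}$ and $W_-=\{u<1\}$ are nonempty. Let $f_\pm$ and $h_\pm$ be the Lipschitz functions equal to $u-1$ and $(u^2-1)/2$ on $W_\pm$, respectively, and to zero elsewhere. Then
\[
\int_\Sigma|\nabla f_\pm|^2=\int_\Sigma\langle\nabla h_\pm,\nabla\log u\rangle
=-\int_\Sigma h_\pm\,\Delta\log u=c\int_{W_\pm}(u^2-1)^2 ,
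\]
and so
\[
Q(f_\pm)=c\int_{W_\pm}(u-1)^2\big((u+1)^2-2(1+u^2)\big)=-c\int_{W_\pm}(u-1)^4<0 .
\]
Choose $\lambda>0$ such that $f_++\lambda f_-$ has mean zero. As $W_+$ and $W_-$ are disjoint, $Q(f_++\lambda f_-)=Q(f_+)+\lambda^2Q(f_-)<0$. This contradicts \eqref{stability}. Hence $u\equiv1$ and $K\equiv0$.

(3) The holomorphic one-forms on $\Sigma$ form a space of dimension $g$, so two independent ones vanish at $g-2$ given points. Their quotient is a nonconstant holomorphic map $\Phi:\Sigma\to\mathbb{S}^2\subset\mathbb{R}^3$ of degree at most $(2g-2)-(g-2)=g$. Hersch's lemma \cite{H,YY} says that, after composing $\Phi$ with a M\"obius transformation, we may assume $\int_\Sigma\Phi=0$. Summing \eqref{stability} over the three components of $\Phi$ gives
\[
4c\,|\Sigma|+8\pi(g-1)=\int_\Sigma(2+|A|^2)\leq\int_\Sigma|\nabla\Phi|^2=8\pi\deg\Phi\leq 8\pi g .
\]
Thus $c\,|\Sigma|\leq2\pi$.
\end{proof}

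\end{document}
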